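\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{say}[thm]{}

\renewcommand{\o}{{\mathcal O}}
\renewcommand{\a}{{\mathbb A}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\f}{{\mathbb F}}
\newcommand{\pf}{^{\rm perf}}
\newcommand{\sing}{\operatorname{Sing}}
\newcommand{\aff}{\operatorname{Aff}}
\newcommand{\cl}{\operatorname{Cl}}
\newcommand{\step}[1]{\medskip{\it #1}}

\begin{document}

\title{What does a continuous bijection determine?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, over arbitrary fields, a Zariski-continuous bijection between normal, projective varieties of dimension at least 3 is an isomorphism, up to perfection. The inverse is not assumed to be continuous. Over uncountable fields we prove a converse of Chevalley's theorem on constructible sets. Both results fail for affine varieties over countable fields.
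\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A morphism of schemes has two parts, a continuous map $|X|\to |Y|$ and a map of structure sheaves. Building on work of Lieblich and Olsson, Koll\'ar proved that the second part is often redundant \cite[Thm.~2]{kol}. In characteristic 0, a homeomorphism between normal, projective, geometrically irreducible varieties is algebraic if the dimension is at least 4, or if it is 3 and the fields are finitely generated. The book \cite{klos} adds dimensions $\geq 2$ over uncountable fields of characteristic 0. Castle and O'Gorman \cite{co} treat quasi-projective varieties over uncountable, algebraically closed fields of any characteristic.

All these results assume continuity in both directions. We consider two further questions.
\begin{itemize}
\item Is continuity in one direction enough?
\item Which continuous maps are morphisms?
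\end{itemize}
Some obstacles are already present for homeomorphisms.
\begin{itemize}
\item Every permutation of the closed points of a curve is continuous.
\item A normalization can be a homeomorphism, so we work with normal varieties.
\item In characteristic $p$ the topology does not distinguish $X$ from its perfection $X\pf$. (In characteristic 0 we set $X\pf:=X$.)
\item The planes over $\bar\f_p$, for different primes $p$, are homeomorphic \cite{wk}.
\end{itemize}

Our main result removes the continuity of the inverse from Koll\'ar's theorem. It also removes the restrictions on the base fields.

\begin{thm}\label{main}
Let $X$ and $Y$ be normal, quasi-projective varieties over fields $K$ and $L$, and let $\phi:|X|\to|Y|$ be a continuous bijection. Assume that
\begin{enumerate}
\item either $X$ is projective and $\dim X\geq 3$,
\item or $L$ is uncountable and $\dim X\geq 2$.
\end{enumerate}
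Then $\phi$ is induced by an isomorphism of schemes $X\pf\cong Y\pf$.
\end{thm}

If the characteristic is 0 and $X,Y$ are geometrically irreducible, this says that $\phi$ is a field isomorphism $K\cong L$ followed by an isomorphism of $L$-varieties.

Over uncountable fields we do not need bijectivity either. The conclusion of Chevalley's theorem characterizes morphisms.

\begin{thm}\label{chev}
Let $X$ be a normal variety over a field $K$ and $Y$ a variety over an uncountable field $L$. Let $\phi:|X|\to|Y|$ be a continuous map such that $\overline{\phi(X)}$ has dimension $\geq 2$. The following are equivalent.
\begin{enumerate}
\item The image of every constructible set is constructible.
\item $\phi$ is induced by a morphism $X\pf\to Y$ that sends closed points to closed points.
\end{enumerate}
\end{thm}

The extra hypotheses are needed. Over countable fields, continuous bijections from affine varieties remember only the dimension.

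\begin{thm}\label{counter}
Let $X$ be an affine variety and $Y$ a quasi-projective variety of the same dimension, over countable fields $K$ and $L$. Then there is a continuous bijection $|X|\to|Y|$.
\end{thm}

Here $K$ and $L$ may have different characteristics. These bijections satisfy (\ref{chev}.1) by (\ref{basic}). Thus projectivity cannot be dropped from (\ref{main}.1), nor uncountability from (\ref{main}.2) and (\ref{chev}). By \cite{wk}, the bound $3$ in (\ref{main}.1) is optimal for arbitrary fields. There is one case that we have not been able to decide.

\begin{ques}
Does (\ref{main}) hold for projective surfaces over countable fields that are not algebraic over a finite field?
\end{ques}

\begin{say}[Terminology and notation]
A {\it variety} is an integral, separated scheme of finite type over a field. The base field of $X$ is $K$, that of $Y$ is $L$. Subvarieties are closed, and a {\it hypersurface} is a closed subset of pure codimension 1.

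A {\it $c$-point} is a point of codimension $c$. A closed set of codimension $\geq c$ has only finitely many $c$-points. $\sing$ denotes the non-regular locus.

A {\it form} is a homogeneous polynomial on a fixed ambient projective space. A function is {\it nonconstant} if it is transcendental over the base field. {\it Almost all} means all but finitely many.

The letter $q$ stands for an integer power of the characteristic $p$, with $q=1$ in characteristic 0. Elements of $K(X)\pf$ have a power in $K(X)$, so we can talk about their values, zeros and poles.

For a continuous map $\phi$ and a closed subset $V\subset X$, we write $V^+$ for the closure of $\phi(V)$.
\end{say}

\medskip
{\bf Introduction to Sections~\ref{constr.sec}--\ref{pencil.sec}}
\medskip

A continuous bijection matches the subvarieties of $X$ with those of $Y$. The difficulty is that $V^+\subset F^+$ need not imply $V\subset F$. In Section~\ref{force.sec} we prove this implication when $F$ is a divisor and $V$ has codimension 2. Projectivity gives a curve that meets every divisor of $X$. We construct a divisor in $Y$ such that, wherever its preimage meets this curve, it is forced to continue along a prescribed chain of subvarieties. This is the main new step.

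At that stage $\phi$ is still not known to be a homeomorphism, so we cannot quote the earlier theorems. In Section~\ref{pencil.sec} we show directly that pencils on $Y$ pull back to algebraic pencils. For this we glue functions given on two subvarieties, an idea taken from the linkage of divisors in \cite[Sec.~9]{kol}. The uncountable case adapts the boundedness argument for topological pencils of \cite{klos}.

\medskip
{\bf Introduction to Sections~\ref{field.sec}--\ref{ci.sec}}
\medskip

In Section~\ref{field.sec} three pencils give an action of the affine group of $L$ on a curve, and from it an embedding of function fields. Recovering a field from such an action is a familiar device; see for instance \cite{hz}. Theorems~\ref{main} and \ref{chev} are proved in Section~\ref{proof.sec}. Theorem~\ref{counter} is proved in Section~\ref{counter.sec} by a back-and-forth argument in the manner of \cite{wk}. Lemmas on complete intersections are collected in Section~\ref{ci.sec}.

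\section{Constructible maps}\label{constr.sec}

We call a continuous map $\phi:|X|\to|Y|$ {\it constructible} if it satisfies (\ref{chev}.1).

\begin{lem}\label{basic}
\begin{enumerate}
\item A constructible map sends closed points to closed points, and $\dim V^+\leq\dim V$ for every subvariety $V$.
\item A continuous bijection is constructible, and $V\mapsto V^+$ is a dimension preserving bijection on subvarieties. Thus $\dim\phi^{-1}(W)=\dim W$ for closed $W\subset Y$.
\end{enumerate}
\end{lem}

Proof. A constructible point is closed. If $\dim V^+>0$ then $\phi(V)$ contains the generic point of a prime divisor of $V^+$. Its preimages lie on proper subvarieties of $V$, so (1) follows by induction.

In (2), $\phi$ is continuous for the constructible topologies. These are compact and Hausdorff, so $\phi$ is a homeomorphism for them and preserves the open and closed sets, that is, the constructible sets. Injectivity gives $\dim V^+\geq \dim V$. \qed

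\begin{say}[Base change]\label{base}
For normal $X$, let $\pi:\tilde X\to X$ be the normalization in a composite field $\bar K\cdot K(X)$. Then $\tilde X$ is a normal variety over $\bar K$. The map $\pi$ is integral and surjective. It preserves dimensions, satisfies going-up and going-down, and is constructible. The group $\operatorname{Aut}(\bar K\cdot K(X)/K(X))$ acts on $\tilde X$ over $X$, and its fixed field in $\bar K(\tilde X)\pf$ is $K(X)\pf$.
\end{say}

\begin{say}[Morphisms]\label{morph}
Assume that $K=\bar K$ and $\dim Y\geq 1$. Let $\psi:X\pf\to Y$ be a dominant morphism that sends closed points to closed points, and $\theta:L(Y)\to K(X)\pf$ the induced embedding. We claim that $\theta(L)\subset K$, that $K$ is algebraic over $\theta(L)$, and that $\theta$ preserves being nonconstant.

A nonconstant function on $X$ takes almost all values in $K$. If $c\in L$ and $\theta(c)\notin K$, then $\theta(c)$ takes a value that is algebraic over the prime field. So a nonzero element of $L$ maps to a non-unit, which is impossible. If $f\in L(Y)$ is nonconstant, then $\theta(f)$ is transcendental over $\theta(L)$, while its values at the closed points of a dense open set are algebraic over $\theta(L)$. Hence $\theta(f)$ is nonconstant and $K$ is algebraic over $\theta(L)$.

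Thus $\psi$ is the perfection of a finite type morphism to $Y\otimes_LK$, followed by the projection to $Y$. In particular it is constructible. By (\ref{base}) this last conclusion holds for normal $X$ over any field.
\end{say}

\section{Forcing a divisor through a point}\label{force.sec}

\begin{prop}\label{force}
Let $X$ be normal and projective of dimension $n\geq 3$, let $Y$ be normal and quasi-projective, and let $\phi:|X|\to|Y|$ be a continuous bijection. Set $N_0:=\sing X\cup\phi^{-1}(\sing Y)$. Let $F\subset X$ be a prime divisor and $J\not\subset N_0$ a subvariety of codimension 2. If $J^+\subset F^+$ then $J\subset F$.
\end{prop}

Proof. We use (\ref{basic}.2) throughout. Assume that $J\not\subset F$. Then $J$ is an irreducible component of $\phi^{-1}(F^+)$. Pick a 3-point $x\in J\setminus N_0$ that lies on no other component.

\step{Step 1. Three divisors.}
By (\ref{bertini}) there is a prime divisor $S\ni x$ that contains no 2-point of $N_0$, and meets every subvariety of dimension $d\geq1$ in dimension $\geq d-1$. Since $x\notin F$, we have $S\neq F$. So
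$$
B:=\sing(S^+)\cup(S^+\cap F^+)
$$
has codimension $\geq2$ in $Y$. Next choose a prime divisor $A\ni x$, different from $S$, that contains neither $J$ nor any 2-point of $\phi^{-1}(B)$.

Choose a nonzero form $e$ that vanishes on $S^+\cup A^+$ and generates its ideal at the 2-points of $B\setminus\sing Y$. Write the reduced hypersurface $E:=(e=0)$ as $S^+\cup R$, where $R\supset A^+$ is the union of the other components. Let $R^-$ be the union of the prime divisors in $\phi^{-1}(R)$, and set
$$
N:=S\cap R^-\cap\bigl(N_0\cup\phi^{-1}(B)\bigr).
$$
Then $x\in N$, and $N$ has codimension $\geq 3$. Indeed, a 2-point $\eta\in N$ is not in $N_0$, by the choice of $S$. So $\phi(\eta)\in B\setminus\sing Y$, and $A^+$ is the only component of $R$ that can contain it. Thus $\eta\in A$, against the choice of $A$.

\step{Step 2. A curve that meets every divisor.}
By prime avoidance there is a curve $\Gamma\subset X$, cut out by $n-1$ forms, such that $\Sigma:=\Gamma\cap\phi^{-1}(E)$ is finite and $\Gamma$ is disjoint from the following sets of codimension $\geq 2$:
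\begin{itemize}
\item $\sing X$, $\phi^{-1}(\sing E)$ and $\phi^{-1}(A^+\cap F^+)$,
\item the non-divisorial components of $\phi^{-1}(E)$.
\end{itemize}
Thus $\Sigma$ is the disjoint union of $\Sigma_S\subset S$ and $\Sigma_R\subset R^-$. The set $\Gamma^+\cap E$ is finite, and $\Gamma$ meets every prime divisor of $X$.

\step{Step 3. A chain from $\Sigma$ to $x$.}
Choose a form $e_1$ that vanishes on $\phi(\Sigma_R)$, but not at the generic points of $R$, at the 2-points of $R\cap S^+$, or at the images of the 3-points of $N$. Set $W:=R\cap(e_1=0)$. Then $W$ has codimension 2, $W\cap S^+$ has codimension $\geq3$, and $\phi(x)\notin W$.

Let $Q$ be the finite set of 3-points of $S\cap R^-\cap\phi^{-1}(W)$. It is disjoint from $N$. Hence $X$ is regular at $Q$, $S^+$ is regular at $\phi(Q)$, and $\phi(Q)\cap F^+=\emptyset$. By (\ref{bertini}) there is a prime divisor $Z$ of $S$ that contains $x$, $Q$ and $\Sigma_S$, and is not contained in $\phi^{-1}(A^+)$.

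\step{Step 4. Interpolation.}
We apply (\ref{interp}) with $M_0=\Gamma^+$ and the following data.
$$
\begin{array}{c|c|c|c}
i & T_i & W_i & P_i\\ \hline
1 & R & W & \phi(\Sigma_R)\\
2 & S^+ & Z^+ & \phi(Q\cup\Sigma_S)\\
3 & A^+ & A^+\cap F^+ & \{\phi(x)\}
\end{array}
$$
Each $W_i$ supports a Cartier divisor of $T_i$ near $P_i$. For $i=2$ and $i=3$ this holds since $S^+$, respectively $Y$, is regular there.

Condition (\ref{interp}.1) holds near the closed points $\phi(\Sigma)$ since $\Gamma^+\cap E$ is finite and $W\subset R$ avoids $\phi(\Sigma_S)$. It holds near the 3-points $\phi(Q)$ since $(\Gamma^+\cup W)\cap S^+$ has codimension $\geq 3$. It holds near $\phi(x)$ since $\phi(x)\notin W$ and $(\Gamma^+\cup Z^+)\cap A^+$ has codimension $\geq3$.

Condition (\ref{interp}.2) holds since $P_1$ avoids $S^+$, and $P_1\cup P_2$ avoids $A^+\cap F^+$. For (\ref{interp}.3), note that $\phi(Q)$ and $\phi(x)$ are distinct 3-points of $\sing E$, while $\phi(\Sigma)$ consists of closed points outside $\sing E$.

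We get a form $t$ that vanishes on $\Gamma^+$ and cuts out $W_i$ on $T_i$ near $P_i$. Set
$$
D:=\bigl(e^{\deg t}+t^{\deg e}=0\bigr)\subset Y.
$$
Then $D\cap\Gamma^+\subset E$. Since the $T_i$ lie in $E$, we also have $D\cap T_i=W_i$ near $P_i$. In particular $D$ is a nonempty hypersurface. Let $C\subset X$ be a prime divisor with $C^+\subset D$.

\step{Step 5. Following the chain.}
At a regular point of $X$, two prime divisors through the point meet in dimension $\geq n-2$. We use this up to three times.

The divisor $C$ meets $\Gamma$, necessarily at a point $z\in\Sigma$. Suppose that $z\in\Sigma_R$. Then $C\cap R^-$ contains a subvariety $V\ni z$ of dimension $\geq n-2$. As $V^+\subset D\cap R$ passes through $\phi(z)$, it lies in $W$. Now $V\cap S$ has dimension $\geq n-3$ and lies in $S\cap R^-\cap\phi^{-1}(W)$, so it contains a point of $Q$.

In either case $C$ contains a point $y\in Q\cup\Sigma_S$. So $C\cap S$ contains a subvariety $V'\ni y$ of dimension $\geq n-2$. Its image lies in $D\cap S^+$, hence in $Z^+$. By injectivity $V'=Z$, and therefore $x\in C$.

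Finally, $C\cap A$ contains a subvariety $V''\ni x$ of dimension $\geq n-2$. Its image lies in $D\cap A^+$, hence in $F^+$. The only component of $\phi^{-1}(F^+)$ through $x$ is $J$, so $J=V''\subset A$. This contradicts the choice of $A$. \qed

\section{Linkage of divisors and topological pencils}\label{pencil.sec}

\begin{defn}\label{pencil.defn}
Let $X$ be normal and $\phi:|X|\to|Y|$ dominant and constructible. We say that $\phi$ {\it preserves pencils} if, for every nonconstant $f\in L(Y)$, there are a dense open $U\subset\tilde X$ and $g\in\o(U)$ such that, for every point $x\in U$, $f$ is regular at $\phi\pi(x)$ and
$$
g(x)\mbox{ is algebraic over }K\ \Leftrightarrow\ f(\phi\pi(x))\mbox{ is algebraic over }L.
$$
\end{defn}

To check this we may assume that $K=\bar K$, and we may shrink $X$ and $Y$. Then $\lambda:=f\circ\phi$ is a constructible map $|X|\to|\a^1_L|$. Its fibers over closed points are called {\it levels}.

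\begin{lem}\label{vertical}
Assume that a nonconstant $g\in K(X)$ is constant on infinitely many prime divisors, each contained in a level. Then there are a dense open $U\subset X$ and a flat morphism $h:U\to C$ to a curve, with irreducible fibers, such that $h$ is constant on every component of every level in $U$.

If $\lambda$ is constant on almost all fibers of $h$, then the condition of (\ref{pencil.defn}) holds for $f$.
\end{lem}

Proof. Let $K(C)$ be the algebraic closure of $K(g)$ in $K(X)$. The general fiber of $X\dashrightarrow C$ is irreducible, which gives $U$ and $h$. Almost all of the given divisors are closures of fibers of $h$, and they lie in infinitely many levels. A subvariety of $U$ on which $h$ is nonconstant meets almost all of them, so it is not contained in a level.

For the last claim, remove the exceptional fibers and the poles of $g$. Then $h(x)$ is closed iff $\lambda(x)$ is closed. \qed

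\begin{prop}\label{uncount}
If $L$ is uncountable and $\dim Y\geq2$, then every dominant, constructible map from a normal variety to $Y$ preserves pencils.
\end{prop}

Proof. We may assume that $K=\bar K$ and that $X$ is quasi-projective, of dimension $n\geq2$. Fix closed points $x_1,x_2$ in different levels. Among the curves cut out by $n-1$ quadrics through $x_1,x_2$, choose a countable, Zariski dense family of irreducible ones $\Gamma_i$. Each $\lambda(\Gamma_i)$ is cofinite. So, for all but countably many $c\in L$, the level $\lambda^{-1}(c)$ avoids $x_1,x_2$ and meets every $\Gamma_i$. It then contains a prime divisor $D_c$.

Infinitely many of the $D_c$ have the same degree. Hence there is an irreducible family ${\mathcal D}\subset T\times X$ of distinct prime divisors, with $r:=\dim T\geq1$, in which the $D_c$ form a dense subset of $T$. As the $D_c$ are pairwise disjoint, ${\mathcal D}\times_X{\mathcal D}\to T\times T$ is not dominant. Its fibers off the diagonal have dimension $\leq n-2$, so the off-diagonal part of ${\mathcal D}\times_X{\mathcal D}$ has dimension $\leq 2r+n-3$.

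If the general fiber of ${\mathcal D}\to X$ had more than one point, this part would have dimension $\geq n+2(r-1)$. Thus $r=1$ and $K({\mathcal D})$ is purely inseparable over $K(X)$. A power of a nonconstant function on $T$ is then a function $g$ as in (\ref{vertical}).

Suppose that $\lambda$ is nonconstant on a countably infinite set of fibers of $h$. Each has cofinite image, so some level meets all of them. This contradicts the first part of (\ref{vertical}). \qed

\begin{prop}\label{proj}
Under the assumptions of (\ref{force}), $\phi$ preserves pencils.
\end{prop}

Proof. Replace $X$ by $\tilde X$, then $Y$ by a small affine open subset and $X$ by its preimage. Now $K=\bar K$, $Y$ is regular and affine, $f\in\o(Y)$, and $X$ is smooth and quasi-affine. The map $\phi$ is surjective and preserves the dimensions of subvarieties.

For a hypersurface $D\subset Y$ let $\phi^*D$ be the union of the prime divisors in $\phi^{-1}(D)$. By (\ref{force}), together with going-up and going-down for $\pi$, we have the following.
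\begin{enumerate}
\item[(a)] If $A\subset X$ is a prime divisor and $B\subset A^+$ is a subvariety of codimension 2 in $Y$, then $B=V^+$ for some subvariety $V\subset A$.
\item[(b)] If $V\subset X$ is a subvariety of codimension 2 and $V^+\subset D$, then $V\subset\phi^*D$.
\end{enumerate}
Replacing $f$ by a polynomial in $f$, we may assume that it has zeros. Set
$$
X^\circ:=X\setminus\lambda^{-1}(0)\quad\mbox{and}\quad Z_m:=\phi^*(f^m=1)\subset X^\circ.
$$
Call a prime divisor $A$ {\it horizontal} if $\lambda$ is nonconstant on it. Then $f$ takes infinitely many roots of unity as values on $A^+$, so (a) and (b) give:
\begin{enumerate}
\item[(c)] A horizontal prime divisor contains infinitely many subvarieties of codimension 2 in $X$ that lie in $\bigcup_m Z_m$.
\end{enumerate}

\step{Claim \ref{proj}.1.} If $Z_m$ meets two levels, then there is a nonconstant unit $g$ on $X^\circ$ that equals 1 on $Z_m$.
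\medskip

Proof. Apply (\ref{lef}) to $Z_m\subset X$, using any normal, projective compactification. This gives a prime divisor $A_1\subset X$. It meets every component of $Z_m$, so it is horizontal. Hence so are all components of $\phi^*A_1^+$.

Let $x_1,\dots,x_N$ be affine coordinates on $X$. Let $z$ be a general polynomial of large degree that vanishes on $\phi^*A_1^+$ and at two further points in different levels. By Bertini's theorem, $(z=0)$ has one component besides those of $\phi^*A_1^+$, and it contains these two points. So all components of $(z=0)$ are horizontal. By (c) there is a multiple $m'$ of $m$ such that each of them contains a point of $Z_{m'}$ that lies on no other component of $(z=0)$.

The morphism $(z:zx_1:\cdots:zx_N:1)$ embeds $X_z:=(z\neq0)$ and contracts $(z=0)$ to a point. Let $\bar X$ be the normalization of the closure of its image. Apply (\ref{lef}) to $V:=X^\circ\cap X_z\subset\bar X$ and $Z_{m'}\cap V$. A general quadric section of $\bar X$ avoids the finite image of $(z=0)$. So its preimage $A_2\subset X$ is a prime divisor that is disjoint from $(z=0)$. It meets $\phi^*(f=0)$, which is not contained in $(z=0)$.

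If $A_1^+$ met $A_2^+$, then (a) and (b) would give a subvariety in $A_2\cap\phi^*A_1^+$, but this set is empty. Hence there is a $w\in\o(Y)$ that is 0 on $A_1^+$ and 1 on $A_2^+$. Set
$$
f^*:=1+w(f^{m'}-1)\quad\mbox{and}\quad C:=\phi^*(f^*=0).
$$
Then $f^*=1$ on $A_1^+\cup(f^{m'}=1)$, and $f^*=f^{m'}$ on $A_2^+$. So $C$ is disjoint from $A_1$, from $Z_{m'}$ and from $A_2\cap X^\circ$. By (b), it contains the nonempty set $A_2\cap\phi^*(f=0)$.

By (\ref{lef}) there are rational functions $g_1,g_2$ such that
\begin{itemize}
\item $g_1$ has divisor $C$ on $X$ and equals 1 on $Z_m$,
\item $g_2$ has divisor $C\cap V$ on $V$ and equals 1 on $(A_2\cup Z_{m'})\cap V$.
\end{itemize}
Let $\Gamma$ be a component of $(z=0)$, and consider the point of $\Gamma\cap Z_{m'}$ chosen above. Near it, $g_2$ is a unit times a power of the equation of $\Gamma$. It equals 1 on a component of $Z_{m'}$ through this point, so the exponent is 0.

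Thus $g:=g_1/g_2$ is a unit on $X^\circ$ and equals 1 on $Z_m$. On $A_2$ it agrees with $g_1$, which has zeros on $A_2$ but does not vanish identically there. So $g$ is nonconstant. \qed
\medskip

The group $\o(X^\circ)^\times/K^\times$ is free of finite rank. The classes that are constant on every component of $Z_{m!}$ form a saturated subgroup, which is nonzero by the claim. These subgroups decrease with $m$, so they stabilize. We get one nonconstant $g$ that is constant on all components of all $Z_m$, and (\ref{vertical}) applies.

Suppose that the closure of a fiber of $h$ is horizontal. By (c), this fiber meets a component of some $Z_m$ inside $U$. That component is the closure of a different fiber of $h$, which is impossible. So $\lambda$ is constant on the fibers of $h$. \qed

\section{From pencils to fields}\label{field.sec}

In this section $K=\bar K$, the field $L$ is infinite and algebraically closed in $L(Y)$, $\dim Y\geq2$, and $\phi$ preserves pencils. Points of $X$ and of curves are closed points. We shrink $X$ freely; its image still contains a dense open subset of $Y$.

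\begin{say}[Bijective correspondences]\label{corr}
A {\it bijective correspondence} between smooth, projective $K$-curves $B_1,B_2$ is an irreducible curve in $B_1\times B_2$ that is purely inseparable over both factors. Equivalently, it is a $K$-isomorphism $B_1\pf\cong B_2\pf$. For $\p^1$ these are the maps $s\mapsto\mu(s^q)$ with $\mu\in{\rm PGL}_2(K)$.

Let $\Gamma\subset B_1\times B_2$ be constructible. Suppose that infinitely many of its points are alone in their fibers for both projections of $\Gamma$. Then $\dim\Gamma=1$, and exactly one component of $\bar\Gamma$ dominates $B_1$. This component contains almost all of these points, and it is a bijective correspondence.
\end{say}

\begin{defn}
Let $\sigma:L\to K$ be a field embedding and $f\in L(Y)$ nonconstant. We call $F\in K(X)\pf$ a {\it $\sigma$-lift} of $f$ if, for all $x$ in some dense open subset and all $c\in L$,
$$
F(x)=\sigma(c)\ \Leftrightarrow\ f(\phi(x))=c.
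$$
It is enough to have this for almost all $c$, since we can shrink the open subset.
\end{defn}

\begin{lem}\label{unique}
If $F$ is a $\sigma$-lift and $F'$ a $\sigma'$-lift of $f$, then $F'=F^q$ and $\sigma'=\sigma^q$ for some $q$. The number $q$ is determined by $\sigma$ and $\sigma'$.
\end{lem}

Proof. Apply (\ref{corr}) to the image of $(F,F')$ and its points $(\sigma(c),\sigma'(c))$. We get $F'=\mu(F^q)$, and $\sigma'(c)=\mu(\sigma(c)^q)$ for almost all $c$. So $\mu$ is additive and multiplicative on a dense set of pairs, hence it is the identity. The last claim holds since $L$ is infinite. \qed

\begin{prop}\label{pair}
Let $f_1,f_2\in L(Y)$ be algebraically independent. Then, for some $\sigma$, they have $\sigma$-lifts $F_1,F_2$ that are algebraically independent over $K$. On a dense open subset, $f_i\circ\phi$ is constant on the components of the fibers of $F_i$.
\end{prop}

Proof. Set $f_3:=f_2-f_1$. After shrinking $X$, (\ref{pencil.defn}) gives morphisms $h_i:X\to C_i$ to smooth, projective curves, whose nonempty fibers are irreducible, such that each level of $f_i\circ\phi$ is a finite union of fibers of $h_i$.

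The image of $\tau:=(f_1,f_2)\circ\phi$ contains a dense open $\Omega\subset\a^2_L$, and this remains true, with smaller $\Omega$, when we shrink $X$. So almost every level of $f_i\circ\phi$ over $L$ meets infinitely many levels of $f_j\circ\phi$, for $i\ne j$. Hence the maps $(h_i,h_j)$ are dominant, and we may assume that they are flat. In particular, every nonempty fiber of $h_3$ dominates $C_1$.

Let $\aff(L)$ be the group of maps $a\mapsto ua+v$ with $u\ne0$, and write $T_v(a):=a+v$. For $\gamma\in\aff(L)$, let $Z_\gamma\subset X$ be the preimage of the graph of $\gamma$ under $\tau$. Almost all of these graphs meet $\Omega$.

\step{Step 1. The levels over $L$ are the fibers of one map.}
For $a\in L$ let $S_i(a)\subset C_i$ be the finite image of the level $(f_i\circ\phi=a)$. Let $\Gamma_\gamma\subset C_1\times C_2$ be the image of $Z_\gamma$, and $\Delta$ the complement of the image of $X$. If $(\xi,\eta)\notin\Delta$, then any two of the conditions
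$$
\xi\in S_1(a),\qquad \eta\in S_2(\gamma a),\qquad(\xi,\eta)\in\Gamma_\gamma
$$
imply the third.

Let $\delta$ bound the size of the finite fibers of $\Delta\to C_1$, and choose distinct translations $\gamma_0,\dots,\gamma_{2\delta}$. Let $R\subset C_1\times C_1$ be the constructible set of pairs $(\xi,\xi')$ such that $(\xi,\eta),(\xi',\eta)\in\Gamma_{\gamma_j}$ for some $j$ and $\eta$. For $\xi\in S_1(a)$, the fiber $R(\xi)$ is contained in $S_1(a)$.

For almost all $a$, the $2\delta+1$ sets $S_2(\gamma_ja)$ are nonempty and disjoint. Given $\xi,\xi'\in S_1(a)$, one of them contains an $\eta$ with $(\xi,\eta),(\xi',\eta)\notin\Delta$. Hence $R(\xi)=S_1(a)$.

So $R$ has dimension 1 and contains almost all of the diagonal. For a suitable $q\geq1$, the map $\xi\mapsto q\sum_{\xi'\in R(\xi)}[\xi']$ is a rational map from $C_1$ to a symmetric power of $C_1$. Almost all $S_1(a)$ are fibers of it. Let $B_1$ be the smooth, projective model of its image, and define $B_2$ in the same way.

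We get morphisms $\beta_i:X\to B_i$ that factor through $h_i$. For almost all $a\in L$ there is a point $\iota_i(a)\in B_i$ such that
$$
(f_i\circ\phi=a)=\beta_i^{-1}(\iota_i(a))\neq\emptyset.
$$
We remove from $\Omega$ the lines that correspond to the exceptional $a$.

\step{Step 2. The affine group acts on $B_1$.}
Assume that the graph of $\gamma$ meets $\Omega$. For $(a,\gamma a)\in\Omega$, the image of $Z_\gamma$ in $B_1\times B_2$ contains $(\iota_1(a),\iota_2(\gamma a))$, and this point is alone in both of its fibers. By (\ref{corr}) there is a bijective correspondence $\rho_\gamma$ with $\rho_\gamma\iota_1(a)=\iota_2(\gamma a)$ for almost all $a$.

For translations we know more. The set $Z_{T_v}$ is a union of fibers of $h_3$, and each of them dominates $B_1$. So its whole image lies on $\rho_{T_v}$, and
$$
\rho_{T_v}\iota_1(a)=\iota_2(a+v)\quad\mbox{whenever }(a,a+v)\in\Omega.
\eqno{(\ref{pair}.1)}
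$$
For any $\gamma$, choose $\gamma'$ such that the graphs of $\gamma'$ and $\gamma'\gamma$ meet $\Omega$. Then $\rho(\gamma):=\rho_{\gamma'}^{-1}\rho_{\gamma'\gamma}$ satisfies $\rho(\gamma)\iota_1(a)=\iota_1(\gamma a)$ for almost all $a$. This property determines $\rho(\gamma)$. Hence $\rho$ is an injective homomorphism from $\aff(L)$ to the $K$-automorphisms of $B_1\pf$.

\step{Step 3. The field embedding.}
We claim that $B_1\cong\p^1$ and that $\rho(T_1)$ is unipotent.

Suppose that $L$ has characteristic $p$. The $\rho(T_v)$ have finite order, so they are automorphisms of $B_1$ itself. They form an infinite group of exponent $p$. This forces $B_1\cong\p^1$ and $\operatorname{char}K=p$, and then elements of order $p$ are unipotent.

Suppose that $L$ has characteristic 0. Then $\rho(T_1)$ has infinite order and is conjugate to its square. So the ratio of its two inseparable degrees is 1, and it is an automorphism of $B_1$. The genus is therefore at most 1. In genus 1, a power of $\rho(T_1)$ would be the translation by a non-torsion point $b$, with $2b=\alpha(b)$ for an automorphism $\alpha$ of the perfection that fixes the origin. This is impossible, since $2b=\alpha(b)$ has finitely many solutions. In genus 0, the multiplier $\nu$ of $\rho(T_1)$ satisfies $\nu^2=\nu^{\pm q}$. If $\operatorname{char}K=0$, this makes $\nu$ a root of unity, so $\rho(T_1)$ is unipotent.

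It remains to exclude $\operatorname{char}L=0$ and $\operatorname{char}K=p$. In that case apply the same argument with a prime $\ell\neq p$ in place of 2; the element $\rho(T_1)$ is conjugate to its $\ell$th power. In genus 1 the equation $\ell b=\alpha(b)$ has finitely many solutions, since the degrees of the two sides differ. In genus 0 the equation $\nu^\ell=\nu^{\pm q}$ makes $\nu$ a root of unity. Both conclusions contradict $\rho(T_1)$ having infinite order. This proves the claim, and shows that $K$ and $L$ have the same characteristic.

Choose a coordinate $s$ such that $\rho(T_1)=s+1$. The $\rho(T_v)$ commute with it, so $\rho(T_v)=s+\sigma(v)$, where $\sigma:L\to K$ is additive and injective and $\sigma(1)=1$. The image under $\rho$ of multiplication by $u\in L^\times$ normalizes these maps, so it has the form $\chi(u)s^{q(u)}+{\rm const}$. Thus $\sigma(uv)=\chi(u)\sigma(v)^{q(u)}$, and $v=1$ gives $\chi(u)=\sigma(u)$. For $u\neq0,-1$, additivity gives
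$$
\sigma(u+1)s^{q(u+1)}=\sigma(u)s^{q(u)}+s\quad\mbox{for all }s\in\sigma(L).
$$
As $L$ is infinite, $q(u)=1$. So $\sigma$ is a field embedding.

\step{Step 4. The lifts.}
Identify $B_2\pf$ with $B_1\pf$ using one $\rho_{T_{v_0}}$. Then $\rho_{T_v}=\rho(T_{v-v_0})$. Fix $a_0\in L$ such that $\{a_0\}\times\a^1$ meets $\Omega$ and $\iota_1(a_0)\neq\infty$. By (\ref{pair}.1), for almost all $b\in L$,
$$
\iota_2(b)=\iota_1(a_0)+\sigma(b-a_0-v_0)=\sigma(b)+c_2,
$$
where $c_2\in K$ is independent of $b$. Hence $\iota_1(a)=\iota_2(a+v_0)=\sigma(a)+c_1$ for almost all $a$. The functions $F_i:=s\circ\beta_i-c_i$ are the required lifts. The remaining claims hold since $F_i$ comes from $C_i$. \qed

\begin{prop}\label{embed}
There is a field embedding $\theta:L(Y)\to K(X)\pf$ such that $K$ is an algebraic extension of $\theta(L)$, and $\theta(f)$ is a $\theta|_L$-lift of $f$ for every nonconstant $f$.
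\end{prop}

Proof. Any two nonconstant functions are both algebraically independent of a third one. So, by (\ref{pair}) and (\ref{unique}), there is one $\sigma$ such that every nonconstant $f$ has a unique $\sigma$-lift $\theta(f)$. Set $\theta|_L:=\sigma$.

Let $f,k$ be algebraically independent. The points $x$ where both $\theta(f)$ and $\theta(k)$ take values in $\sigma(L)$ are dense. At such a point $f$ and $k$ take the corresponding values at $\phi(x)$. Hence $\theta$ is a field homomorphism on $L(f,k)$.

Now let $f,f'$ be algebraically dependent. If one of $f$, $f'$, $f+f'$ is constant, then additivity follows from the previous case. Otherwise take $k$ independent of $f$. Then $f+k$ and $f'-k$ are independent, so
$$
\theta(f+f')=\theta(f+k)+\theta(f'-k)=\theta(f)+\theta(f').
$$
Products are treated in the same way, using $fk$ and $f'/k$.

For almost all $c\in L$, every component of the zero divisor of $\theta(f-c)$ meets the open set in the definition of a lift. For these $c$, continuity of $\phi$ gives the following.

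\step{Claim \ref{embed}.1.} If $x$ lies on the zero divisor of $\theta(f-c)$ and $f$ is regular at $\phi(x)$, then $f(\phi(x))=c$.
\medskip

Suppose that $K$ is transcendental over $\sigma(L)$, and take $f_i,F_i$ as in (\ref{pair}). There is an $s\in K$, transcendental over $\sigma(L)$, and a component $Z$ of $(F_1=s)$ on which $F_2$ is nonconstant and $f_1\circ\phi$ is constant. So $P(f_1)$ vanishes on $\phi(Z)$ for some nonzero polynomial $P$ over $L$. Then $f:=P(f_1)f_2$ vanishes on $\phi(Z)$, while $\theta(f)$ is nonconstant on $Z$. This contradicts (\ref{embed}.1). \qed

\section{Proofs of the main theorems}\label{proof.sec}

\begin{lem}\label{extend}
Let $K=\bar K$, $X$ normal, $\dim Y\geq2$ and $\phi:|X|\to|Y|$ continuous. Let $\theta:L(Y)\to K(X)\pf$ be an embedding such that $K$ is an algebraic extension of $\theta(L)$. Assume that, for every nonconstant $f\in L(Y)$, infinitely many monic, irreducible polynomials $P$ over $L$ have the following property.
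\begin{enumerate}
\item If a closed point $x$ lies on the zero divisor of $\theta(P(f))$ and $f$ is regular at $\phi(x)$, then $P(f)$ vanishes at $\phi(x)$.
\end{enumerate}
Then $\theta$ comes from a morphism $X\pf\to Y$ that induces $\phi$.
\end{lem}

Proof. Let $Y_0\subset Y$ be a nonempty affine open subset and $X_0:=\phi^{-1}(Y_0)$. We claim that $\theta(\o(Y_0))$ is regular on $X_0$. If not, then by normality some element of it has a pole along a prime divisor $\Gamma\subset X_0$.

Restrict the valuation of $\Gamma$ to $L(Y)$. By Abhyankar's inequality, the residue field of the restriction has transcendence degree $\geq\dim Y-1\geq1$ over $L$. So there are $a_1,a_2\in\o(Y_0)$ such that $\theta(a_1/a_2)$ restricts to a nonconstant function on $\Gamma$. Multiplying both by a suitable element, we may assume that $\theta(a_2)$ has a pole along $\Gamma$.

Pick a closed point $x\in\Gamma$ at which $X$ is smooth, $\theta(a_1/a_2)$ is regular, and $\Gamma$ is the only zero or pole of $\theta(a_2)$. Let $G$ be the minimal polynomial over $L$ of the value of $\theta(a_1/a_2)$ at $x$, and set
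$$
f:=a_2^{\deg G}\,G(a_1/a_2)\in\o(Y_0).
$$
Near $x$ we have $\theta(f)^q=u/v$ for some $q\geq1$, where $v$ is a positive power of the equation of $\Gamma$, and $u$ vanishes at $x$ but not on $\Gamma$. Therefore $x$ lies on the zero divisor of $\theta(P(f))$ for every nonconstant $P$. By (1), two coprime polynomials in $f$ vanish at $\phi(x)$. This is impossible, and the claim follows.

Thus $\theta$ defines a morphism $\psi:X\pf\to Y$, and $\psi(x)$ lies in every affine neighborhood of $\phi(x)$. If $x$ is closed then so is $\psi(x)$, hence $\psi(x)=\phi(x)$. The preimages of a closed set under $\psi$ and $\phi$ are then closed sets with the same closed points. So $\psi$ induces $\phi$. \qed

\begin{thm}\label{alg}
Let $X$ be normal and let $\phi:|X|\to|Y|$ be a dominant, constructible map that preserves pencils. Assume that $\dim Y\geq2$, and that $\dim Y\geq3$ if $L$ is finite. Then $\phi$ is induced by a morphism $X\pf\to Y$, unique up to a power of the Frobenius.
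\end{thm}

Proof. {\it Reduction to $K=\bar K$.} Assume the result for $\tilde X$, and let $\theta$ be the resulting embedding of function fields. For $\tau$ in the group of (\ref{base}), uniqueness gives $\tau\circ\theta=\theta^q$ for some $q$. Since a nonconstant $\theta(f)$ has a finite orbit, $q=1$. So $\theta$ takes values in $K(X)\pf$. As $X$ is normal and $\pi$ is integral and surjective, the morphism descends to $X\pf$ and induces $\phi$. Uniqueness descends as well. From now on $K=\bar K$.

\step{$L$ infinite.} Apply (\ref{embed}) to the regular locus of $Y$, viewed as a variety over the algebraic closure of $L$ in $L(Y)$. The argument for (\ref{embed}.1) works on all of $X$, and gives (\ref{extend}.1) for almost all monic, linear $P$. This proves existence. By (\ref{morph}), any morphism that induces $\phi$ gives lifts of all nonconstant functions. So uniqueness follows from (\ref{unique}).

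\step{$L$ finite.} Fix a nonconstant $t\in L(Y)$, and let $U$ and $g$ be as in (\ref{pencil.defn}). Let $X_\eta$ be the generic fiber of $g:U\to\a^1_K$ and $Y_\eta$ the generic fiber of $t$. Then $X_\eta=U\cap\phi^{-1}(Y_\eta)$, so $\phi_\eta:|X_\eta|\to|Y_\eta|$ is dominant and constructible.

We check that $\phi_\eta$ preserves pencils. Let $f$ be independent of $t$, and shrink $U$ so that (\ref{pencil.defn}) holds for $f$ with a function $g'$. Let $V\subset U$ be a subvariety. The functions $g,g'$ are independent on $V$ iff, for infinitely many values of $g$, there is a point of $V$ where $g$ has this algebraic value and $g'$ is transcendental. The same criterion holds for $t,f$ on the constructible set $\phi(V)$. By (\ref{pencil.defn}) the two conditions are equivalent, as required.

The field $L(t)$ is infinite and $\dim Y_\eta\geq2$. So $\phi_\eta$ is induced by a morphism, unique up to Frobenius. This gives uniqueness for $\phi$, and an embedding $\theta:L(Y)\to K(X)\pf$. By (\ref{morph}), $K(g)$ and $\theta(L(t))$ have the same algebraic closure. Hence $K$ is algebraic over $\f_p$.

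Shrink $U$ so that $\theta$ defines a morphism $\psi:U\pf\to Y_0$ that satisfies going-down, where $Y_0\supset\phi(U)$ is an affine open subset on which $t$ is regular. Suppose that $\psi(x)\neq\phi(x)$ for a closed point $x\in U$. By (\ref{bertini}) there is a prime divisor $D\subset Y_0$ that contains $\psi(x)$ but not $\phi(x)$, and on which $t$ is nonconstant. By going-down, some generization $x'$ of $x$ maps under $\psi$ to the generic point of $D$. Then $x'\in X_\eta$, so $\phi(x')=\psi(x')$. Hence $\phi(x)\in D$, a contradiction.

Thus $\phi=\psi$ on the closed points of $U$. By continuity, (\ref{extend}.1) holds for almost all $P$, and (\ref{extend}) applies. \qed

\begin{say}[Proof of (\ref{chev})]
We may replace $Y$ by the closure of $\phi(X)$. Then (2) implies (1) by (\ref{morph}). The converse follows from (\ref{uncount}), (\ref{alg}) and (\ref{basic}.1). \qed
\end{say}

\begin{say}[Proof of (\ref{main})]
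By (\ref{basic}), $\phi$ is constructible and $\dim X=\dim Y$. It preserves pencils by (\ref{proj}) or (\ref{uncount}). So, by (\ref{alg}), it is induced by a morphism $\psi:X\pf\to Y$. By (\ref{morph}), $K(X)\pf$ is algebraic over $L(Y)$.

Let $Y'\to Y$ be the normalization in a finite, separable subextension. Then $\psi$ factors through a constructible map to $Y'$. Since $\psi$ is injective, $Y'\to Y$ is injective and \'etale over a dense open subset of $Y$.

We use a theorem of Poonen \cite{poo}: if a morphism of finite type schemes over a field has image of positive dimension, then some closed point has a residue field that is purely inseparable over that of its image. Applied over our open subset, it gives a fiber of $Y'\to Y$ of degree 1. So $Y'=Y$, and $K(X)\pf=L(Y)\pf$.

By (\ref{morph}), $K$ and $L$ have the same algebraic closure $k$ in this field. So $\psi$ is the perfection of a bijective morphism of normal $k$-varieties that is purely inseparable on function fields. By Zariski's main theorem, it is an isomorphism on perfections. \qed
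\end{say}

\section{Affine varieties over countable fields}\label{counter.sec}

\begin{say}[Proof of (\ref{counter})]
Write $x\leq x'$ if $x$ is in the closure $\bar x'$ of $x'$. Call a finite set $P\subset|X|$ {\it saturated} if it contains the generic point of $X$ and, for all $v,v'\in P$, the generic points of $\bar v\cap\bar v'$. Every finite set lies in a saturated one. For $x\in X$ there is then a smallest $r_P(x)\in P$ with $x\leq r_P(x)$. The {\it $P$-stratum} $r_P^{-1}(v)$ is open and dense in $\bar v$. We use the same terms for $Y$.

A {\it stage} is a bijection $\phi:P\to Q$ between saturated sets that preserves dimensions, and such that $v\leq v'$ implies $\phi(v)\leq\phi(v')$. A stage $\phi':P'\to Q'$ {\it extends} $\phi$ if it agrees with $\phi$ on $P$, and
$$
r_Q(\phi'(x))=\phi(r_P(x))\quad\mbox{for all }x\in P'.
$$
This relation is transitive. The two generic points form a stage. We show that every stage has an extension that includes given points $x_0\in X$ and $y_0\in Y$.

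Choose a saturated $P_1\supset P\cup\{x_0\}$. We define $\phi'$ on $P_1\setminus P$ in order of increasing dimension. For $x\in P_1\setminus P$, the images of the points of $P_1$ below $x$ have smaller dimension, and lie in the closure of $\phi(r_P(x))$. By repeated use of (\ref{bertini}), the $Q$-stratum of $\phi(r_P(x))$ contains a new point of dimension $\dim\bar x$ that is above all of them. We take it as $\phi'(x)$.

Next choose a saturated $Q'\supset\phi'(P_1)\cup\{y_0\}$. For $y\in Q'\setminus\phi'(P_1)$, set $v:=\phi^{-1}(r_Q(y))$. Note that $\dim\bar y<\dim\bar v$. Since $\bar v$ is affine, every dense open subset of it contains a hypersurface that is closed in $X$. Indeed, take $(1+zw=0)$, where $z$ vanishes on the complement and $w$ is chosen suitably. So the $P_1$-stratum of $v$ contains a subvariety $\bar x$, closed in $X$, of dimension $\dim\bar y$. We choose these subvarieties pairwise disjoint and set $\phi'(x):=y$.

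Each such $\bar x$ is contained in $\bar v'$ if $v\leq v'\in P_1$, and is disjoint from $\bar v'$ for all other $v'\in P_1$. So the enlarged set $P'$ is saturated, and $\phi'$ is a stage that extends $\phi$.

As $|X|$ and $|Y|$ are countable, we get a chain of stages whose union is a bijection $\phi:|X|\to|Y|$. If $P\to Q$ is one of them and $y\in Q$, then $\phi(x)\leq y$ iff $\phi(r_P(x))\leq y$. Hence $\phi^{-1}(\bar y)$ is the union of the finitely many $\bar v$ with $v\in P$ and $\phi(v)\leq y$. So $\phi$ is continuous. \qed
\end{say}

\section{Complete intersections}\label{ci.sec}

\begin{lem}\label{bertini}
Let $V$ be a quasi-projective variety of dimension $\geq2$ over a field $k$. Let $F\subset V$ be closed of codimension $\geq2$, and $O\subset V\setminus F$ a finite set of points. Then there is a prime divisor that contains $F$ and no point of $O$. If $V$ is projective, we can choose it to meet every subvariety of dimension $d\geq1$ in dimension $\geq d-1$.
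\end{lem}

Proof. Let $V'$ be an irreducible component of $V_{\bar k}$. By Bertini's theorem \cite[6.3]{jou}, a general form of large degree that vanishes on the preimage of $F$ cuts out an irreducible hypersurface of $V'$. It contains no preimage of a point of $O$. Take its image under the integral surjection $V'\to V$. \qed

\begin{lem}\label{interp}
Let $Y$ be a quasi-projective variety and $M_0\subset Y$ a closed subset. For $i=1,\dots,r$ let $W_i\subset T_i\subset Y$ be closed subsets and $P_i\subset W_i$ a finite set of points. Assume that $W_i$ is the support of an effective Cartier divisor $G_i$ on $T_i$ near $P_i$, and that
\begin{enumerate}
\item $(M_0\cup W_1\cup\dots\cup W_{i-1})\cap T_i\subset W_i$ near $P_i$,
\item $P_i\cap W_j=\emptyset$ for $j>i$,
\item no point of $\bigcup_iP_i$ is in the closure of another one.
\end{enumerate}
Then there is a form $t$ that vanishes on $M_0$, such that $(t=0)\cap T_i=W_i$ near $P_i$ for every $i$.
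\end{lem}

Proof. We construct closed subschemes $M_i$ supported in $M_0\cup W_1\cup\dots\cup W_i$. By (1), for $m_i\gg1$ the scheme $M_{i-1}\cap T_i$ is contained in $m_iG_i$ near $P_i$. Let $M_i$ be the scheme-theoretic union of $M_{i-1}$ and the closure of $m_iG_i$.

A local equation of $m_iG_i$ lifts to a function that vanishes on $M_{i-1}$, hence on $M_i$. So $M_i\cap T_i=m_iG_i$ near $P_i$. By (2), the same holds for $M_r$.

For $y\in P_i$ choose a form $t_y$ that vanishes on $M_r$ and defines $m_iG_i$ at $y$. By (3) there are forms $c_y$ that vanish at all the other points but not at $y$. We may assume that all $c_yt_y$ have the same degree. By Nakayama's lemma, $t:=\sum_y c_yt_y$ defines $m_iG_i$ at every point of $P_i$. \qed
\medskip

We use the following Lefschetz theorem of Ji \cite[Thm.~1.1(1)]{ji}; in characteristic 0 it is due to Ravindra and Srinivas \cite{rs}. If $\bar V\subset\p^N$ is a normal, projective variety of dimension $\geq3$ over an algebraically closed field, and $\bar A$ is a general quadric section, then $\cl(\bar V)\to\cl(\bar A)$ is injective.

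\begin{lem}\label{lef}
Let $\bar V$ be as above, $V\subset\bar V$ a smooth, dense open subset and $Z\subset V$ a hypersurface. For a general quadric section $\bar A$, the prime divisor $A:=\bar A\cap V$ has the following property. Every divisor $C$ on $V$ that is disjoint from $A\cup Z$ is the divisor of a rational function $g$ that equals 1 on $A\cup Z$.
\end{lem}

Proof. Let $E_i$ be the prime divisors in $\bar V\setminus V$. By Bertini's theorems, $\bar A$ is normal and irreducible, and the $E_i|_{\bar A}$ are exactly the prime divisors in $\bar A\setminus A$, each occurring once. So $\bar C|_{\bar A}=\sum n_iE_i|_{\bar A}$ for some integers $n_i$. By Ji's theorem, $\bar C-\sum n_iE_i$ is the divisor of a function $g$. It has no zeros or poles on $\bar A$, so we can scale it to be 1 there.

Let $Z_1$ be a component of $Z$ and $Z'$ the normalization of its closure in $\bar V$. Since $g$ is a unit on $Z_1$, its divisor on $Z'$ is supported on the finitely many prime divisors $F$ that lie over $\bar V\setminus V$. These have positive dimension.

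As $\bar A$ is general, its preimage in $Z'$ contains none of them, and meets each $F$ at a smooth point of $Z'$ that lies on no other one. There $g$ is a unit times a power of the equation of $F$, and it equals 1 on the preimage of $\bar A$. So the exponent is 0. Hence $g$ is constant on $Z_1$, and the constant is 1 since $Z_1$ meets $A$. \qed

\begin{thebibliography}{KLOS23}

\bibitem[CO26]{co}
B.~Castle and R.~O'Gorman, \emph{Topological reconstruction theorems over uncountable algebraically closed fields}, arXiv:2607.14472.

\bibitem[HZ96]{hz}
E.~Hrushovski and B.~Zilber, \emph{Zariski geometries}, J. Amer. Math. Soc. \textbf{9} (1996), 1--56.

\bibitem[Ji21]{ji}
L.~Ji, \emph{The Noether--Lefschetz theorem in arbitrary characteristic}, arXiv:2107.12962.

\bibitem[Jou83]{jou}
J.-P.~Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progress in Math. 42, Birkh\"auser, 1983.

\bibitem[Kol20]{kol}
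J.~Koll\'ar, \emph{What determines a variety?}, arXiv preprint, February 2020.

\bibitem[KLOS23]{klos}
J.~Koll\'ar, M.~Lieblich, M.~Olsson and W.~Sawin, \emph{What determines an algebraic variety?}, Annals of Math. Studies 216, Princeton Univ. Press, 2023.

\bibitem[Poo01]{poo}
B.~Poonen, \emph{Points having the same residue field as their image under a morphism}, J. Algebra \textbf{243} (2001), 224--227.

\bibitem[RS06]{rs}
G.~V.~Ravindra and V.~Srinivas, \emph{The Grothendieck--Lefschetz theorem for normal projective varieties}, J. Algebraic Geom. \textbf{15} (2006), 563--590.

\bibitem[WK81]{wk}
R.~Wiegand and W.~Krauter, \emph{Projective surfaces over a finite field}, Proc. Amer. Math. Soc. \textbf{83} (1981), 233--237.

\end{thebibliography}

\end{document}
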